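\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Main Theorem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[Set-theoretic equations and zero-cycles]
{Algebraic subsets cut out by $n$ hypersurfaces in an $n$-dimensional projective variety and the Chow group of zero-cycles}
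\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14M10, 14C25, 13C40, 13E15}
\keywords{Set-theoretic complete intersection, arithmetic rank, zero-cycle, graded ring}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of any characteristic, and let $H$ be ample. We determine which closed subsets of $X$ are the zero set of $n$ forms: the only obstruction is the class of $H^n$ in the Chow group of zero-cycles. In particular, a point is a set-theoretic complete intersection if and only if its class is proportional to $H^n$. This is the projective counterpart of a theorem of Murthy. It follows that the Eisenbud--Evans bound for projective space holds on $X$ exactly when $\CH_0(X)_{\Q}=\Q$, for instance on every rationally connected variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1974 Moh \cite{moh} found prime ideals of height two in $\Bbbk[[x,y,z]]$ needing arbitrarily many generators, and proposed such primes as test cases for the question of whether a space curve is a set-theoretic complete intersection. Gonz\'alez and Planas-Vilanova \cite{gp} have recently given a new family, with explicit generators, and have brought this question forward again. Cowsik and Nori \cite{cn} answered it in positive characteristic, and a positive answer for formal curves has been announced by Asgharzadeh \cite{asg}.

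In a ring which is not regular there is an obstruction: the cycle of a complete intersection is rationally equivalent to zero. The basic case is the homogeneous coordinate ring of a smooth projective variety $X$ of dimension $n$, whose one-dimensional homogeneous primes are the points of $X$. If a point is the zero set of $n$ forms, its class in $\CH_0(X)_{\Q}$ is proportional to $H^n$. By Mumford's theorem \cite{mumford} this is a real restriction. For points of a smooth \emph{affine} variety, the Chow class is the only obstruction. This is due to Murthy and Swan \cite{ms} for surfaces and to Murthy \cite{murthy} in general; see also \cite{bms}. Their proofs depend on the cancellation of projective modules, which is not available on a projective variety.

A second classical problem leads to the same question. By Kronecker's argument, every closed subset of $X$ is the zero set of $n+1$ forms. For $X=\PP^n$, Eisenbud and Evans \cite{ee} showed that $n$ forms suffice for every nonempty closed subset, extending the result of Kneser \cite{kneser} on space curves (see also Storch \cite{storch}). Their method uses a polynomial variable.

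We settle both questions for every smooth projective variety over an algebraically closed field. A closed subset is the zero set of $n$ forms if and only if a multiple of $H^n$ is represented by a zero-cycle supported on it, with positive degree on each connected component. To our knowledge, the sufficiency is new already for a point on a complex surface. It applies to all closed subsets of Fano varieties, it identifies the points of a K3 surface that are cut out by two forms, and it turns Bloch's conjecture for regular surfaces into a statement about pairs of curves meeting at a single point.

Some things are not achieved here. Our equations have enormous degrees, and we do not treat non-graded local rings. We also say nothing about $n-1$ equations, and thus nothing about curves in $\PP^3$; see \cite{hp} and \cite{dj} for that problem.

The proof has three ingredients. Moving arguments of a standard kind, in the spirit of Bloch \cite{bloch}, reduce the problem to finitely many smooth curves on a surface. There we start from two equations which define the given cycle together with a small residual scheme, and we carry the residual along the rational equivalence in many small steps. One of the operations, $(g,h)\mapsto(h^e+gU,g^r)$, is familiar from the theory of Mennicke symbols \cite{bass}. Finally we remove what is left of the residual. This requires a Diophantine argument and curve singularities whose branches are indexed by roots of unity. The next section describes these steps.

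\section{Statement of the main theorem and plan of the proof}

\begin{notation}
The ground field $\Bbbk$ is algebraically closed. On a projective variety $V$ with an ample divisor $H$, a \emph{form} of degree $\nu\geq1$ is a section of $\OO(\nu)=\OO_V(\nu H)$. If the zero scheme $V(f_1,\dots,f_n)$ is finite, $[f_1,\dots,f_n]$ denotes its cycle. Cycles may have rational coefficients. We write $\Rat(V)$ for the $\Q$-span of the divisors of rational functions on integral projective curves contained in the smooth locus $V_{\rm sm}$. On a curve, $\sim$ is linear equivalence and $\sim_{\Q}$ is linear equivalence of a positive multiple.
\end{notation}

\begin{theorem*}
Let $X$ be a smooth projective variety of dimension $n\geq1$, let $H$ be ample, and let $Y\subsetneq X$ be a nonempty closed subset with connected components $Y_1,\dots,Y_\ell$. The following are equivalent.
\begin{itemize}
\item[(a)] $Y$ is the zero set of $n$ forms.
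\item[(b)] $H^n=z_1+\dots+z_\ell$ in $\CH_0(X)_{\Q}$, where each $z_i$ is a zero-cycle of positive degree supported on $Y_i$.
\end{itemize}
\end{theorem*}

For connected $Y$, condition (b) says that $H^n$ vanishes in $\CH_0(X\setminus Y)_{\Q}$. We deduce the Main Theorem by applying the next result to a blow-up of $X$.

\begin{theorem}\label{thm-cycles}
Let $V$ be a normal projective variety of dimension $n\geq2$, let $H$ be very ample, and let $\eta$ be a transversal intersection of $n$ hyperplanes, contained in $V_{\rm sm}$. Let $A\neq0$ be an effective zero-cycle on $V_{\rm sm}$ with $A\in\Q\eta+\Rat(V)$. Then there are forms $f_1,\dots,f_n$ such that $[f_1,\dots,f_n]$ is a positive multiple of $A$.
\end{theorem}

The first step, Theorem~\ref{FirstStep}, reduces Theorem~\ref{thm-cycles} to a surface $\Sigma$. The second, Theorem~\ref{SecondStep}, realizes the rational equivalence on smooth curves $T_i=V(x_i)$ in $\Sigma$. We then work with pairs of forms such that
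\[
[g,h]=\lambda A+\sum_iB_i ,
\]
where the \emph{residual part} $B_i$ lies on $T_i$ and is small compared with $\lambda A$. The third step, Theorem~\ref{ThirdStep}, exchanges $B_i$ for an equivalent divisor on $T_i$, and allows us to hand a point over to another curve. The fourth step, Theorem~\ref{FourthStep}, removes a residual part whose class on $T_i$ is proportional to $H$. In the fifth step, Theorem~\ref{FifthStep}, repeated exchanges bring all residual parts into such classes, and they are then removed one by one.

\section{Reduction to smooth curves on a surface}

\begin{lemma}\label{lem-moving}
Let $V$ be a projective variety of dimension $n\geq2$, let $W\supseteq\Sing V$ be closed of codimension at least $2$, and let $\zeta\in\Rat(V)$ be supported off $W$. Then $\zeta$ is a combination of principal divisors on the components of a reduced projective curve $\Lambda\subset V\setminus W$. If $n\geq3$, one can require that $\Lambda$ have embedding dimension at most $2$ everywhere and no singular point in a given finite set $\Pi$.
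\end{lemma}

\begin{proof}
A multiple of $\zeta$ is the push-forward of $\dv\varphi$, where $\varphi$ is a rational function on the disjoint union $\Gamma$ of the normalizations of finitely many distinct curves in $V_{\rm sm}$. Embed $\Gamma$ in $\PP^m$, hence in $V\times\PP^m$, and let $\nu$ be the projection to $V$. Write $\dv\varphi=\sum_{q\in Q}n_qq$ with $n_q\neq0$. Let $C\subset V_{\rm sm}$ be a general complete intersection curve of large degree through $\nu(Q)$. It is smooth and meets $W$ only in points of $\nu(Q)$. Let $C_q$ be the curve of the form $C\times\{\mathrm{pt}\}$ through $q$. Then $\Lambda_0=\Gamma\cup\bigcup C_q$ has only nodes.

Let $S$ be the intersection of $n+m-2$ general divisors of large degree containing $\Lambda_0$. It is a surface, smooth over $V_{\rm sm}$ by \cite{ka}, and $S\cap\nu^{-1}(W)$ is finite off $\Lambda_0$. If $n\geq3$, we have moreover:
\begin{itemize}
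\item[(i)] $S\cap\nu^{-1}(C)$ is finite off $\bigcup C_q$;
\item[(ii)] $\nu|_S$ is unramified off a finite set;
\item[(iii)] the pairs $s\neq s'$ in $S$ with $\nu(s)=\nu(s')$, which we call \emph{partners}, form a set of dimension at most $1$.
\end{itemize}
These are dimension counts. Off $\Lambda_0$, the points in (i), the vertical tangent directions of $S$ and the pairs in (iii) depend on at most $3-n$, $3-n$ and $4-n$ parameters. At the smooth points of $\Lambda_0$ where $\nu|_{\Lambda_0}$ is unramified, the vertical tangent directions depend on at most $2-n$ parameters. Pairs with exactly one member in $\Lambda_0$ depend on at most $3-n$.

Take a sufficiently ample line bundle $\mathcal L$ on $S$ and a general section $\sigma_2$, with divisor $D_2$. By Serre vanishing, $\varphi\cdot\sigma_2|_\Gamma$ extends to a section $\sigma_1$ of $\mathcal L(-\sum n_qC_q)$. Choose a general extension, with divisor $D_1$. Then $\Phi=\sigma_1/\sigma_2$ extends $\varphi$ and has divisor $\sum n_qC_q+D_1-D_2$. Choose also a function $\gamma$ with divisor $\Gamma+D_3-D_4$, where $D_3,D_4$ are general and very ample. Each $D_i$ avoids any finite set given in advance, except that $D_1$ contains $D_2\cap\Gamma$. In particular the $D_i$ lie over $V_{\rm sm}$. Computing $\dv\Phi\cdot\dv\gamma$ in both orders expresses $\dv\varphi$ by principal divisors on the $C_q$ and the $D_i$. So $\zeta$ is a combination of principal divisors on $\Lambda=C\cup\nu(D)$, where $D=\bigcup D_i$.

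No component of $\Lambda$ lies in $W$. If this was already true of $\nu(\Gamma)$, then $\nu(D)$ avoids $W$, and all the new principal divisors are supported off $W$ because $\zeta$ is. If in addition $\nu(Q)$ avoids $W$, so does $\Lambda$. Hence three applications of the construction give $\Lambda\cap W=\emptyset$.

Let $n\geq3$. By (iii), $\nu|_S$ is finite, and a general $D_i$ contains no pair of partners and only finitely many points having a partner. Choosing $D_2,D_1,D_3,D_4$ in this order, we may assume that $D$ contains no pair of partners and avoids $\nu^{-1}(\Pi)$ and the finite sets of (i) and (ii). For $s\in D$, every branch of $\Lambda$ at $\nu(s)$ then lies in the image of the formal germ $(S,s)$, which is a smooth surface germ. Off $\nu(D)$ the curve $\Lambda$ is smooth.
\end{proof}

\begin{theorem}\label{FirstStep}
In the situation of Theorem~\ref{thm-cycles}, there are forms $F_1,\dots,F_{n-2}$, meeting transversally on $V_{\rm sm}$, whose zero set $\Sigma$ is an integral surface with the following properties: $\Sigma\cap\Sing V$ is finite, $\Sigma$ contains $A$, and $A\in\Q[y,y']+\Rat(\Sigma)$ for two forms $y,y'$ on $\Sigma$ whose common zeros are finitely many smooth points.
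\end{theorem}

\begin{proof}
We may assume $n\geq3$. Let $A-c\eta\in\Rat(V)$, and apply Lemma~\ref{lem-moving} with $W=\Sing V$ and $\Pi=\eta$. Choose a general basis $y_1,\dots,y_n$ of the span of the linear forms defining $\eta$. Then $V(y_{n-1},y_n)\cap\Lambda\subseteq\eta$, and $y_n$ is a parameter on $\Lambda$ at each point of $\Lambda\cap\eta$. For $e\gg0$ and $i\leq n-2$, Serre vanishing gives forms
\[
F_i\equiv y_i^e \pmod{y_{i+1},\dots,y_n}
\]
vanishing on $\Lambda$. Take them general.

Off $\eta$, the forms $y_{n-1},y_n$ have no common zero on $\Sigma$, and we may vary each $F_i$ by $(y_{n-1},y_n)H^0(\mathcal I_\Lambda(e-1))$. So the $F_i$ are transversal on $V_{\rm sm}\setminus(\Lambda\cup\eta)$, and $\Sigma\cap\Sing V$ is finite. At a point of $\Lambda\setminus\eta$ of embedding dimension $\epsilon$, the $dF_i$ are general in a conormal space of dimension $n-\epsilon$. Their dependence is a condition of codimension $3-\epsilon$, so it does not occur. At a point of $\eta$, the differential $dF_i$ is a combination of $dy_{i+1},\dots,dy_n$ in which $dy_{i+1}$ occurs, because some local function $y_{i+1}+Uy_n$ vanishes on $\Lambda$. Thus the $F_i$ are transversal there too.

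A general hyperplane section of $\Sigma$ is smooth and connected \cite[\S3.3]{laz}, so $\Sigma$ is irreducible. It contains $\Lambda\cup\eta$, hence $A$, and $A-c\eta\in\Rat(\Sigma)$. Finally, $[y_{n-1},y_n]=e^{n-2}\eta$ on $\Sigma$.
\end{proof}

\begin{theorem}\label{SecondStep}
Let $\Sigma$ be an integral projective surface and $\Xi\supseteq\Sing\Sigma$ a finite set. Every element of $\Rat(\Sigma)$ supported off $\Xi$ is a combination of principal divisors on smooth curves $V(x)$, where $x$ is a form without zeros in $\Xi$.
\end{theorem}

\begin{proof}
All curves below avoid $\Xi$, and we compute modulo the span of the divisors in the statement. If $V(g)$ is smooth, the class of $[g,y]/(\deg g\deg y)$ does not depend on $y$. By symmetry it does not depend on $g$ either; call it $\theta$. For $V(g)$ reduced and $V(g,y)$ finite, put $c(g,y)=[g,y]-(\deg g\deg y)\,\theta$. Any integral curve avoiding $\Xi$ is a component of a reduced $V(g)$. A rational function on it, extended by $1$ to the other components, is a quotient of two forms. By Lemma~\ref{lem-moving}, it therefore suffices to prove $c(g,y)=0$.

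If $y$ vanishes at no singular point of $V(g)$, then a general $y_1=y^a+Ug$ with $a\gg0$ defines a smooth curve, and $a\,c(g,y)=c(y_1,g)=0$. If $y,y'$ generate the same ideal at every singular point of $V(g)$, then $yv\equiv y'v'\pmod g$ for forms $v,v'$ of the kind just treated. Consequently $c(g,y)=\sum_sc_s(g,y)$, summed over the singular points, where $c_s(g,y)$ depends only on the ideal $y\OO_{V(g),s}$ and takes products to sums.

We prove $c_s(g,y)=0$ by induction on the multiplicity of $g$ at $s$. Let $V(x)$ be a general smooth curve through $s$, so that $c_s(g,x)=c(x,g)=0$. Dividing $y$ in $\OO_{V(g),s}$ by the largest possible power of $x$, we may assume $y\notin(g,x)$ at $s$. We may also represent its ideal by a form which is nonzero at the other singular points of $V(g)$ and defines a curve smooth off $s$. On $V(x)$, the order of $y$ at $s$ is less than that of $g$, so $y$ has smaller multiplicity than $g$. By induction, $c_s(g,y)=c(g,y)=c(y,g)=0$.
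\end{proof}

\section{Exchanging a residual part}

\begin{notation}\label{not-surface}
Until the end of the proof of Theorem~\ref{FifthStep}, $\Sigma$ is an integral projective surface with finitely many singular points, and $A\neq0$ is an effective integral zero-cycle on $\Sigma_{\rm sm}$. Replacing $H$ by a multiple, we assume that it is very ample and that $H^1(\OO(\nu))=0$ for $\nu\geq1$.

Fix an integer $\bar t$. We consider at most $\bar t$ distinct smooth irreducible curves $T_i=V(x_i)\subset\Sigma_{\rm sm}$, with $t_i=\deg x_i\leq\bar t$, and we put $d_i=\deg H|_{T_i}$. The positive constants $c,C,\eps_0,\eps_1,\dots$ depend only on $\Sigma,H,A,\bar t$, and $C$ may change from line to line. Let $q$ be the characteristic of $\Bbbk$ if it is positive, and $q=2$ otherwise. In local computations we trivialize $\OO(1)$, and each symbol $*$ stands for some unit.
\end{notation}

\begin{definition}
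A \emph{presentation} is a pair of forms $(g,h)$ with finitely many common zeros, all in $\Sigma_{\rm sm}$, together with a decomposition $[g,h]=\lambda A+\sum B_i$ such that:
\begin{itemize}
\item $\lambda>0$, the cycle $B_i$ lies on $T_i$, and $A$ and the $B_i$ have pairwise disjoint supports;
\item at each point $p$ of $B_i$ we have $h\equiv *x_i^{k_p}\pmod g$ for some $k_p\geq1$.
\end{itemize}
We write $\alpha=\deg g$ and $\beta=\deg h$. For $p\in B_i$ we call $k_p$ the \emph{exponent} and put $\tau_p=\ord_p(g|_{T_i})$, so that $B_i=\sum k_p\tau_p\,p$. Let $\tau_i=\sum_{p\in B_i}\tau_p$. The \emph{size} of the presentation is the largest of the numbers $k_p/\beta$ and $\tau_i/\alpha$.
\end{definition}

A \emph{block} is a finite subscheme supported on one curve $T_i$ whose ideal at each of its points is $(x_i^a,w_p)$, with $a$ independent of $p$. Its \emph{weight} is $at_i+\sum_p\ord_p(w_p|_{T_i})/d_i$.

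\begin{lemma}\label{lem-interp}
Let $Z$ be a disjoint union of at most $\bar t+1$ blocks. If $\nu$ exceeds the sum of their weights by at least $C$, then the forms of degree $\nu$ surject onto $H^0(\OO_Z(\nu))$, and those vanishing on $Z$ separate points and tangent vectors off $Z$.
\end{lemma}

\begin{proof}
For one block, $\mathcal I_Z(\nu)$ has a filtration with quotients $\OO(\nu-at_i)$ and $\OO_{T_i}(\nu-bt_i)(-\sum\ord_p(w_p)p)$, where $0\leq b<a$. These have no $H^1$ once $\nu$ exceeds the weight by a constant. By Castelnuovo--Mumford regularity, $\mathcal I_Z(\nu)$ is also globally generated after enlarging the constant. For several blocks, interpolate on one of them and multiply by forms which vanish on the others and are nonzero at its points. One more degree gives the separation property.
\end{proof}

\begin{lemma}\label{lem-forward}
There is $\eps_0$ with the following property. Let $(g,h)$ be a presentation, and let $e$ and $M_p$, for $p\in\bigcup B_i$, be positive integers. Let $Z_0$ be a possibly empty block at whose points $g\neq0$. Suppose that $\alpha\leq e\beta/2$, and that $1$, all $ek_p$, $\sum M_p\tau_p$ and the weight of $Z_0$ are at most $\eps_0e\beta$. Then there is a form $g_1=h^e+gU$, with any prescribed restriction to $Z_0$, such that
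\[
g_1=*x_i^{ek_p}+*g^{M_p}\qquad\text{at each }p\in B_i .
\]
If $r$ is a common multiple of the $M_p$, then $(g_1,g^r)$ is a presentation with cycle $er[g,h]$, in which $k_p,\tau_p$ have become $erk_p/M_p$ and $M_p\tau_p$.
\end{lemma}

\begin{proof}
At $p\in B_i$ write $h^e=*x_i^{ek_p}+g\xi$. It suffices to have $U\equiv g^{M_p-1}-\xi$ modulo $(x_i^a,g^{M_p})$, where $a=\max ek_p$. On $Z_0$ we can solve for $U$, because $g$ is a unit there. Since $\deg U\geq e\beta/2$, Lemma~\ref{lem-interp} applies. The last assertion is immediate.
\end{proof}

By Lemma~\ref{lem-interp}, the form $U$ can still be varied freely to first order at each point off $Z_0\cup\bigcup B_i$. In particular, a general $g_1$ is nonzero at any given point off $V(g,h)\cup Z_0$. We now come to the third step.

\begin{theorem}\label{ThirdStep}
There are $c$ and $\eps_1\leq1/10$ with the following property. Let $(g,h)$ be a presentation. Fix $i$ and write $T,x,t,d,B,\tau$ for the data with index $i$. Assume that $g|_T\neq0$, that all exponents on $B$ equal $k$ (any positive integer if $B=0$), and that no other $B_l$ meets $T$.

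Let $e,r,j,J$ be positive integers with $ek=Jj$, where $J>1$ is a power of $q$. Let $b\geq0$ be an integer. If $b>0$, let $o\in T\cap T_{i'}$, $i'\neq i$, be a point with $g(o)\neq0$, and let $\iota$ be the intersection multiplicity of the two curves at $o$. Put
\begin{equation}\label{eq-P}
P=2de\beta-r(d\alpha-2J\tau)-dtj-b\iota .
\end{equation}
Suppose that $P\geq cj$, that $\alpha\leq e\beta/2$, and that $P+b\iota$, $ek$, $Jr\tau$, all $ek_p$ and all $r\tau_l$ are at most $\eps_1e\beta$. Then there is a presentation $(g',h')$ with $\lambda'=4Jer\lambda$,
\[
\alpha'=r\alpha+jt\in[e\beta,3e\beta],\qquad \beta'=2J(2e\beta-jt)\in[3Je\beta,4Je\beta],
\]
and the following residual parts.
\begin{itemize}
\item[(1)] $B'_i$ consists of $P$ distinct points lying on no other $T_l$, each with $k'_p=2ek$ and $\tau'_p=1$.
\item[(2)] The other parts are multiplied by $4Jer$, with $k'_p=4Jek_p$ and $\tau'_p=r\tau_p$. If $b>0$, the part on $T_{i'}$ receives in addition the cycle $2ekb\iota\cdot o$, with exponent $2Jb$.
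\item[(3)] On $T$ we have $B'_i+2ekb\iota\cdot o\sim4JerB$ modulo $\mathbb ZH$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $z=x^j$ and $\delta=r\alpha+jt-2e\beta$. Then $\delta d=2Jr\tau-P-b\iota$, which gives the stated ranges for $\alpha'$ and $\beta'$ if $\eps_1$ is small.

\smallskip
\noindent\emph{A section on the thickened curve.} On $V(z)$, let $\mathcal D$ be the Cartier divisor with equation $g^{2Jr}$ at the points of $B$ and $x_{i'}^{-b}$ at $o$. The line bundle $\OO(\mathcal D)(-\delta)$ has degree $P\geq cj$ on $T$. Filter it by powers of $x$. For $c$ large, the quotients have no $H^1$ and the restriction to $T$ is very ample. So it has a section whose restriction to $T$ has $P$ simple zeros, lying neither on $V(g)$ nor on another $T_l$. Let $w_p$ be its local equations at these zeros, and put $w_o=x_{i'}^b$. Call these $P$ points, and $o$ if $b>0$, the \emph{new points}. We obtain a meromorphic section $\varphi$ of $\OO_{V(z)}(\delta)$ which equals $*g^{2Jr}$ on $B$, equals $*w_p^{-1}$ at the new points, and is a unit elsewhere. Lift the $w_p$ to $\OO_{\Sigma,p}$.

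\smallskip
\noindent\emph{The first equation.} Apply Lemma~\ref{lem-forward} with all $M_p=r$, requiring $g_1\equiv w_p\pmod{(z^2,w_p^2)}$ at the new points. Then $g_1\varphi$ is regular on $V(z)$. It lifts to a form $\zeta$, since $r\alpha-e\beta\geq e\beta/2$. Put
\[
g'=zg^r+g_1\zeta,\qquad G=g_1^2 .
\]
We are free to add $zg_1U'$ to $g'$, where $\deg U'=r\alpha-e\beta$.

At $p\in B$ we have $g_1=*z^J+*g^r$. Hence $g'\equiv u_1z^{J+1}\pmod{g_1}$ and $g'\equiv u_2G^{J+1}\pmod z$, with $u_1,u_2$ units. As $J+1$ is invertible in $\Bbbk$, there is a unit $u$ with $u^{J+1}\equiv-u_1/u_2\pmod{(g_1,z)}$. Choose a unit $v$ congruent to $u_2$ modulo $z$ and to $-u_1u^{-J-1}$ modulo $g_1$. Then
\[
g'=v\,(G^J+u^Jz^J)(G-uz)+zg_1\xi
\]
for some $\xi$. By Lemma~\ref{lem-interp} we can choose $U'$ so that $\xi\in(z^{2J},G^{2J})$ at all $p\in B$, since this block has weight $2ekt+4Jr\tau/d$. Multiplying by $(G^J-u^Jz^J)/(G-uz)$, we see that
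\begin{equation}\label{eq-divides}
g'\ \text{ divides }\ {*}G^{2J}+{*}z^{2J}\quad\text{at each }p\in B .
\end{equation}
At $p\in B_l$ with $l\neq i$, the form $z$ is a unit. So a general such $U'$ also gives $g'=*x_l^{ek_p}+*g_1$ there.

\smallskip
\noindent\emph{The second equation.} Consider the meromorphic section $w=G/z$ on the curve $F=V(g')$. Off $T$ it is regular, and there $[g',w]=2[g_1,g^r]=2er[g,h]$. Since $g'|_T=g_1^2\varphi$, every point $p$ of $F\cap T$ lies on $V(g_1)$. There are three cases.
\begin{itemize}
\item If $p\in B$, then $w^{2J}$ is a unit on $F$, by \eqref{eq-divides}.
\item If $p$ is new, then $g$ and $\zeta$ are units, so $g'=*z+*g_1$. On $F$ we get $w=*z=*g_1=*w_p$.
\item Otherwise $\varphi$ is a unit, so $g'=zh_1+*G$ with $h_1\equiv g^r\pmod{g_1}$. On $F$ we get $w=*h_1$. The ideal $(g',h_1)=(G,h_1)$ has colength $2er$ times that of $(g,h)$.
\end{itemize}
Thus $w^{2J}$ is a regular section of $\OO_F(\beta')$. As $\beta'>\alpha'$, it lifts to a form $h'$. The local descriptions give $\lambda'$, (1) and (2). Multiplying $\dv(\varphi|_T)\sim\delta H$ by $2ek$ gives (3).
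\end{proof}

\section{Removing a residual part}

In this section $T,x,t,d,B,\tau$ again refer to a fixed index. We assume throughout that $B\neq0$, that all exponents on $B$ equal $k$, and that no other part meets $T$. We say that $B$ \emph{can be removed} from a presentation of size at most $\eps$ if there is a presentation of size at most $C\eps$ whose cycle is a positive multiple of $[g,h]-B$, and in which the remaining exponents have been multiplied by a common factor. We first treat an extremely short residual.

\begin{lemma}\label{lem-last}
There is $\eps_2$ such that $B$ can be removed whenever the size is at most $\eps_2$, $\alpha\leq\beta$, $k\tau\leq\eps_2\alpha$ and $B\sim\delta H$ for an integer $\delta$. Each remaining ratio $k_p/\beta$, $\tau_l/\alpha$ grows by a factor of at most $C$.
\end{lemma}

\begin{proof}
First apply Lemma~\ref{lem-forward} with $e=4$, all $M_p=r=\lceil8\beta/\alpha\rceil$ and $U$ general. At the points of $A\cap T$, the order of $g_1|_T$ is at most that of $g|_T$. Off $V(g,h)$ the zeros of $g_1|_T$ are simple. The hypotheses persist, with $9\eps_2$ in place of $\eps_2$. So we may assume that the part $R$ of $\dv(g|_T)$ lying off $V(g,h)$ is reduced, of degree at least $d\alpha/2$.

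Let $\varphi\in H^0(\OO_T(\delta))$ have divisor $B$, so that $\delta=k\tau/d$. Put
\[
m=\lfloor\beta/2\delta\rfloor,\quad l=\beta-m\delta,\quad r=m\alpha-t,\quad a=l+rk,\quad G=g^m .
\]
Then $\beta/2\leq l\leq\beta$, and $N:=r\beta+lt=m(l\alpha+r\delta)$. For $\eps_2$ small, $m$ and $m\alpha/\beta$ are as large as we please. Therefore
\begin{equation}\label{eq-van}
H^1\bigl(T,\OO_T(-it)((m-1)R)\bigr)=0\qquad\text{for }1\leq i\leq l .
\end{equation}

For $p\in R$ let $u_p$ be a local unit such that $u_p^l\varphi^{rm}$ and $h^r$ have the same value at $p$. Define an effective Cartier divisor $\mathcal D$ on $V(x^{l+1})$ by the local equations
\[
G^a\ \text{ on }B,\qquad G^l+x^lh^r\varphi^{-rm}\ \text{ on }A\cap T,\qquad
\frac{G^{l+1}-(xu_p)^{l+1}}{G-xu_p}\ \text{ at }p\in R .
\]
Its restriction to $T$ is the divisor of $G^l\varphi^{rm}$, a section of $\OO_T(N)$.

We claim that the $u_p$ can be chosen so that $\OO(\mathcal D)\cong\OO(N)$. Suppose this holds on $V(x^i)$, where $1\leq i\leq l$. On $V(x^{i+1})$ the discrepancy comes from $H^1(T,\OO_T(-it))$. Replacing $u_p$ by $u_p+x^{i-1}gs_p$ preserves its value at $p$ and multiplies the local equation by $1+x^is_p/g^{m-1}$ modulo $x^{i+1}$. The $s_p/g^{m-1}$ are arbitrary principal parts with poles bounded by $(m-1)R$. By \eqref{eq-van} they can cancel the discrepancy. This proves the claim.

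Let $\bar f$ be the section of $\OO(N)$ on $V(x^{l+1})$ with divisor $\mathcal D$ that restricts to $G^l\varphi^{rm}$ on $T$. The local equations and the choice of the values of the $u_p$ show that $\bar f-x^lh^r$ is divisible by $g$. Lifting the quotient to a form $\zeta$, we get an extension $f=x^lh^r+g\zeta$ of $\bar f$. We may add $x^{l+1}gU$ to it, where
\[
\deg U=ml\alpha+mr\delta-\alpha-(l+1)t .
\]
On $B$ we have $f=*x^a+*G^a+x^{l+1}g\xi$. We choose $U$ so that $\xi\in(x^a,G^a)$, and so that $f=*x_i^{rk_p}+*G^l$ at each point $p$ of any other part $B_i$, as in Lemma~\ref{lem-forward}. The block on $B$ has weight $at+ml\tau/d+mr\delta$. Apart from the term $mr\delta$, all the weights are small compared with $ml\alpha$. So Lemma~\ref{lem-interp} permits this choice.

Consider $w=G/x$ on $V(f)$, a meromorphic section of $\OO(r)$. On $B$, the power $w^a$ is a unit. At $p\in R$, the power $w^{l+1}$ is a unit, because $(G-xu_p)f=*G^{l+1}+*x^{l+1}$. On $A\cap T$ we have $f=*G^l+x^lh_1$ with $h_1\equiv h^r\pmod g$, so $w^l=*h_1$. There are no other points in $V(f)\cap T$. Hence, for $L=al(l+1)$, the section $w^L$ is regular. It lifts to a form $h'$, as $Lr>N$, and
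\[
[f,h']=Lmr\,([g,h]-B).
\]
On the remaining parts the exponents are $Lrk_p/l$ and the orders are $ml\tau_p$. Since $\deg h'=Lr$, $l\geq\beta/2$ and $N\geq ml\alpha$, the ratios are bounded as asserted.
\end{proof}

The hypothesis $k\tau\leq\eps_2\alpha$ is much stronger than smallness of the size, which bounds $k\tau$ only by a small multiple of $\alpha\beta$. The fourth step closes this gap.

\begin{theorem}\label{FourthStep}
There is $\eps_3$ such that $B$ can be removed whenever the size is at most $\eps_3$ and $B$ is $\Q$-linearly equivalent on $T$ to a multiple of $H$.
\end{theorem}

\begin{proof}
Fix powers $e,J$ of $q$ with $e\geq12d/\eps_1$ and $J\geq(2e)^{100}$. Let $\eps_3$ be small in terms of $c,J,\eps_1,\eps_2$. Replacing $h$ by a power does not change the size. So we may assume that $B$ is linearly equivalent to an integer multiple of $H$, a property preserved by Theorem~\ref{ThirdStep} when $b=0$, and that
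\begin{equation}\label{eq-inv}
J\mid k,\qquad \beta\geq J\alpha,\qquad J\tau\leq\eps_1\alpha/3 .
\end{equation}

\smallskip
\noindent\emph{Making the degrees large.} We apply Theorem~\ref{ThirdStep} repeatedly, with $b=0$, these $e,J$, and $j=ek/J$. Each time we choose $r$ prime to $q$ with $cj\leq P\leq cj+2d\alpha$. Then $r\alpha\leq3e\beta$ by \eqref{eq-P}, and
\[
JP\leq(ck/\beta+2d/e)\,e\beta\leq\eps_1e\beta/3 .
\]
So the theorem applies and \eqref{eq-inv} is preserved. The ratio $k/\beta$ decreases geometrically. On the other parts, $\tau_l/\alpha$ does not increase, and $k_p/\beta$ is multiplied by $(1-tk/2J\beta)^{-1}$ at each stage, hence by at most $2$ in total.

Index the data by the stage $i\geq1$. Implied constants below are independent of $i$. We have
\[
k_i=(2e)^ik_0,\qquad\beta_i\geq(3eJ)^i\beta_0,\qquad J\leq\beta_i/\alpha_i\leq4J,
\]
\begin{equation}\label{eq-ratio}
\frac{\alpha_{i+1}}{\beta_{i+1}}=\frac{\alpha_i}{\beta_i}\cdot\frac{r_i}{4eJ}\,\bigl(1+O(k_i/\beta_i)\bigr).
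\end{equation}
In particular $k_i^{100}=O(\alpha_i)$.

\smallskip
\noindent\emph{Avoiding resonance.} At a given stage and for $I\in\{q,q^2\}$, put $\theta_I=2d\beta/(d\alpha-2I\tau)$. These numbers lie in $[2J,10J]$. Call the stage \emph{resonant} if each of them is within $\alpha^{-1/4}$ of a fraction with denominator at most $k^2$. We have
\[
q/\theta_q-1/\theta_{q^2}=(q-1)\alpha/2\beta .
\]
So at a late resonant stage $\alpha_i/\beta_i=\xi_i+O(\alpha_i^{-1/4})$, where $\xi_i$ is a positive fraction with numerator and denominator $O(k_i^4)$.

Suppose that the stages $10s$ and $11s$ are both resonant. By \eqref{eq-ratio},
\[
\prod_{10s\leq i<11s}\frac{r_i}{4eJ}=\frac{\xi_{11s}}{\xi_{10s}}+O\bigl((3eJ)^{-5s/2}\bigr).
\]
Since the $r_i$ are prime to $q$, the reduced denominator on the left lies between $J^s$ and $(4eJ)^s$. The denominator of $\xi_{11s}/\xi_{10s}$ is $O((2e)^{88s})$, which is less than $J^s$ for large $s$. So the two fractions are distinct, and they differ by at least $(4eJ^2)^{-s}$. This is impossible for large $s$. Hence there are arbitrarily late nonresonant stages.

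\smallskip
\noindent\emph{Making the residual short.} Stop at a late nonresonant stage, and choose $I$ such that $\theta=\theta_I$ is not approximable as above. By Dirichlet's theorem there are integers $v\in[1,k^2]$ and $v'$ such that $\omega=v\theta-v'$ satisfies $|\omega|\leq k^{-2}$. Necessarily $|\omega|\geq\alpha^{-1/4}$. If $\omega>0$, put $(e',r')=(v,v')$. If $\omega<0$, put $(e',r')=(\mu v,\mu v'-1)$, where $\mu=\lfloor1/|\omega|\rfloor-1$. In both cases
\[
e'\leq k^2\alpha^{1/4},\qquad \alpha^{-1/4}\leq e'\theta-r'\leq2k^{-2}.
\]
Apply Theorem~\ref{ThirdStep} once more, with $e',r',I$ in place of $e,r,J$, and $j=e'k/I\leq k^3\alpha^{1/4}$. Now
\[
P=(d\alpha-2I\tau)(e'\theta-r')-dtj ,
\]
so $cj\leq P\leq2d\alpha/k^2$ at a late stage, and the hypotheses hold. The new presentation satisfies
\[
\frac{k'\tau'}{\alpha'}\leq\frac{2e'k\cdot2d\alpha/k^2}{e'\beta}\leq\frac{4d}{k},
\]
which tends to zero with the stage. Lemma~\ref{lem-last} now removes the residual part.
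\end{proof}

\section{Proof of the main theorem}

\begin{theorem}\label{FifthStep}
Suppose that $A\in\Q[y,y']+\Rat(\Sigma)$, where $y,y'$ are forms whose common zeros are finitely many smooth points. Then $[g,h]=\lambda A$ for some forms $g,h$ and some $\lambda>0$.
\end{theorem}

\begin{proof}
\emph{The curves.} Choose a general smooth curve $T_0=V(x_0)\subset\Sigma_{\rm sm}$ through $A$. On it choose a $\Q$-divisor $E$ of degree zero, disjoint from $A$, with $E\sim_{\Q}A$ modulo $\Q H$. Replacing $y$ by a general $y^a+Uy'$, we may assume that $V(y)$ is reduced and lies in $\Sigma_{\rm sm}$. Comparing $[y,y']$ with $[y,x_0]$ shows that $E\in\Rat(\Sigma)$. By Theorem~\ref{SecondStep},
\begin{equation}\label{eq-rel}
E=E_1+\dots+E_s,\qquad E_i\sim_{\Q}0\ \text{ on }T_i,
\end{equation}
for distinct smooth curves $T_i=V(x_i)$ avoiding $A$ and $\Sing\Sigma$.

For a large integer $N$, Riemann--Roch gives a form $h$ cutting out $NA+D$ on $T_0$, where $D$ is reduced, disjoint from $A$, and of degree bounded independently of $N$. Choose one more smooth curve $T_{s+1}$ passing through $D$ transversally to $T_0$, also of bounded degree. Thus $\bar t$, and with it all our constants, can be fixed independently of $N$. The pair $(x_0,h)$ is a presentation with $\lambda=N$ and the single part $B_{s+1}=D$, whose exponents are $1$.

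\smallskip
\noindent\emph{The classes.} To a presentation attach the vector of classes
\[
\chi=(B_i/\lambda)_i\in\bigoplus_i\Pic(T_i)_{\Q}/\Q H .
\]
A \emph{transfer} of amount $\rho\in\Q_{>0}$, at a point $o\in T_i\cap T_{i'}$ not in $A$, subtracts $\rho o$ from the component $i$ of $\chi$ and adds it to the component $i'$. Finitely many transfers change the initial $\chi$ into zero. Indeed, transferring $D/N$ from $T_{s+1}$ to $T_0$ gives $(-E,0,\dots,0)$. By \eqref{eq-rel}, the entries of $(E,-E_1,\dots,-E_s,0)$ add up to the zero cycle, so this vector is a sum of transfers. Subdividing, we may assume that all amounts are at most $\eps^2$, for any prescribed $\eps>0$. It remains to realize the transfers by presentations.

\smallskip
\noindent\emph{Realizing a transfer.} Let $C_1\geq1$ be a constant to be determined, and let $\eps$ be a sufficiently small positive rational number. Call a presentation \emph{admissible} if $k_p\leq\eps_0\beta$ and $\deg B_i\leq2C_1\eps^2\lambda$ for all $p$ and $i$. The initial one is admissible if $N$ is large. By B\'ezout's theorem, an admissible presentation satisfies
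\[
\lambda\deg A\leq\alpha\beta H^2\leq2\lambda\deg A .
\]

We first rescale. Apply Lemma~\ref{lem-forward} with $M_p=ek_p/(\eps\alpha)$, and with $e$ and $r$ large and divisible. This is allowed, because $\sum M_p\tau_p\leq CC_1\eps e\beta$. The cycles $B_i/\lambda$ do not change. Now all exponents equal $k=\eps\beta$, which we may take to be an integer divisible by $q$, and $\tau_i\leq CC_1\eps\alpha$. We may also assume that $g$ vanishes identically on no $T_i$, and is nonzero at any given point outside the support of the cycle.

Suppose that no part other than $B_i$ meets $T_i$, and that $o$ is outside the support of the cycle. Let $0\leq\rho\leq\eps^2$. Apply Theorem~\ref{ThirdStep} on $T_i$ with $J=q$, with $r$ large and divisible, with $b\iota=2J\rho r\lambda/k$, and with the least $e$ for which $P\geq cj$. Then
\[
r\alpha\leq3e\beta,\qquad b\iota\leq C\eps e\beta,\qquad P\leq cj+2d\beta\leq(c+2d)\eps e\beta ,
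\]
so the hypotheses hold. By (2) and (3) of that theorem, $\chi$ changes by the transfer of amount $\rho$ at $o$. The new exponents are at most $C\eps\beta'$. Since $r\alpha\geq e\beta/2$,
\[
\frac{\deg B'_i}{\lambda'}=\frac{kP}{2Jr\lambda}\leq(c+2d)\,\eps^2\,\frac{\alpha\beta}{\lambda}\leq C_1\eps^2 ,
\]
where we take $C_1\geq2(c+2\max d_i)\deg A$.

We begin by performing this operation on $T_{s+1}$ with $\rho=0$. Afterwards each part lies on no curve other than its own and has degree at most $C_1\eps^2\lambda$. For each required transfer from $T_i$ to $T_{i'}$, we perform the operation on $T_i$ with the given $\rho$, and then on $T_{i'}$ with $\rho=0$. The intermediate presentation is admissible, and the second operation restores the two properties just stated. Thus the bounds do not deteriorate, however many transfers there are.

We arrive at $\chi=0$. After a final rescaling, all exponents are equal and the size is at most $CC_1\eps$. For $\eps$ small, at most $\bar t$ applications of Theorem~\ref{FourthStep} remove all the residual parts.
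\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cycles}]
Apply Theorem~\ref{FifthStep} to an integral multiple of $A$ on the surface of Theorem~\ref{FirstStep}. High powers of $g$ and $h$ extend to forms on $V$. Together with $F_1,\dots,F_{n-2}$ they cut out a multiple of $A$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The case $n=1$ is clear, so let $n\geq2$.

(a)$\Rightarrow$(b). We may assume that the $n$ forms have the same degree $a$. Let $\pi$ be the blow-up of the ideal they generate, with exceptional Cartier divisor $E=\sum E_i$, where $E_i$ lies over $Y_i$. The class $D=a\pi^*H-E$ is pulled back from $\PP^{n-1}$, so $D^n=0$ and
\[
(a\pi^*H)^n=\sum_iE_i\cdot\sum_{j=0}^{n-1}(a\pi^*H)^{n-1-j}D^j .
\]
Both $\pi^*H$ and $D$ are nef and their sum is ample. So the $i$-th term is a zero-cycle of positive degree on $E_i$. Pushing forward gives (b).

(b)$\Rightarrow$(a). Give $Y$ its reduced structure and put $W=\Sing Y$, which has codimension at least $2$ in $X$. Let $\pi\colon V\to X$ be the normalized blow-up of $Y$, with $\mathcal I_Y\OO_V=\OO_V(-E)$. Over $X\setminus W$ the variety $V$ is smooth and $E$ is a projective bundle over $Y\setminus W$. For $a\gg0$ the divisor $L=a\pi^*H-E$ is ample. The class $\pi_*(L^n)-a^nH^n$ is a combination of fixed zero-cycles on $Y$ with coefficients $O(a^{n-1})$. By (b), for large $a$ we have $\pi_*(L^n)=\sum z'_i$, with $z'_i$ of positive degree on $Y_i$.

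We may take $z'_i$ effective and supported off $W$. This is clear if $Y_i$ is a point. Otherwise choose a connected curve in $Y_i$ containing the support of $z'_i$, with no component in $W$. Write $z'_i$ as a sum of cycles of positive degree on the components, and use Riemann--Roch on their normalizations. Lift $\sum z'_i$ to an effective cycle $A$ on $E$.

Let $\eta$ be a general linear section for a very ample multiple $mL$; it avoids $E$. Put $\zeta=A-m^{-n}\eta$. Then $\pi_*\zeta\in\Rat(X)$ is supported off $W$. By Lemma~\ref{lem-moving} it is a combination of principal divisors on curves avoiding $W$, and each such curve lifts birationally to $V_{\rm sm}$. So, modulo $\Rat(V)$, the cycle $\zeta$ is a sum of cycles of degree zero in fibres over $X\setminus W$. These fibres are projective spaces, whence $\zeta\in\Rat(V)$.

Theorem~\ref{thm-cycles} now gives $n$ sections of positive multiples of $L$ whose common zeros lie in $E$. They define forms on $X$ which vanish on $Y$ and have no common zero off $Y$.
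\end{proof}

\section{Consequences and examples}

\begin{corollary}\label{cor-ee}
For a smooth projective variety $X$ of dimension $n\geq1$, the following are equivalent.
\begin{itemize}
\item[(1)] $\CH_0(X)_{\Q}=\Q$.
\item[(2)] For every ample $H$, every nonempty closed subset is the zero set of $n$ forms.
\item[(3)] For some ample $H$, every point is the zero set of $n$ forms.
\end{itemize}
In this case every nonempty finite subset of $X$ is, as a set, a full fibre of a finite morphism $X\to\PP^n$.
\end{corollary}

\begin{proof}
The equivalences follow from the Main Theorem. For the last assertion, add a form vanishing at no point of the set, and equalize the degrees by taking powers.
\end{proof}

For three-dimensional graded rings, the answer to Moh's question takes the following form.

\begin{corollary}
Let $R$ be a three-dimensional standard graded normal domain over $\Bbbk$, with $\operatorname{Proj}R$ smooth and with torsion divisor class group. For a homogeneous prime $\mathfrak p$ of height two, the following are equivalent.
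\begin{itemize}
\item[(1)] $\mathfrak p$ is the radical of an ideal generated by two homogeneous elements.
\item[(2)] $\mathfrak p$ is the radical of an ideal generated by two elements.
\item[(3)] The class of $R/\mathfrak p$ in $\CH_1(\operatorname{Spec}R)$ is torsion.
\end{itemize}
\end{corollary}

\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. For $X=\operatorname{Proj}R$ we have $\CH_1(\operatorname{Spec}R)=\CH_0(X)/H\cdot\Pic(X)$; see \cite[Example~2.6.3]{fulton}. Since $\Pic(X)_{\Q}=\Q H$, condition (3) says that the point $\mathfrak p$ is proportional to $H^2$. The Main Theorem gives two forms, and high powers of them lie in $R$.
\end{proof}

\begin{example}
Corollary~\ref{cor-ee} applies to all rationally chain connected varieties, hence to all Fano varieties \cite{kollar}. Over $\mathbb C$ it also applies to Enriques surfaces \cite{bkl}. For a complex surface with $p_g=0$ and irregularity zero, Bloch's conjecture \cite{bloch} is equivalent to the assertion that each point is the whole intersection of two hypersurface sections.
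\end{example}

\begin{example}
On a complex projective K3 surface, $H^2$ is a multiple of the Beauville--Voisin class, the class of any point on a rational curve \cite{bv}. So a point is the zero set of two forms exactly when it has this class, whatever the polarization. Every other point needs three. For instance, every point on a line of a smooth quartic surface in $\PP^3$ is the only common point of the quartic and two further surfaces.
\end{example}

\end{document}
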